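\documentclass[oneside,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{emptyremark}[theorem]{}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\Lie}{Lie}
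\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{char}

\title{The Agashe--Stein divisibility for modular abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A/\Q$ be an optimal quotient of $J_0(N)$ attached to a newform, with $L(A,1)\neq0$. Agashe and Stein observed that the Birch and Swinnerton-Dyer conjecture forces the order of $A^\vee(\Q)$ to divide the product of the Manin constant, the order of the Shafarevich--Tate group, and the Tamagawa numbers of $A$ at all places. Melistas proved this for semi-stable elliptic curves. We prove it in every dimension and at every level, including the $2$-part.
\end{abstract}

\maketitle

\section{Introduction}

Let $f=\sum a_nq^n$ be a newform of weight $2$ on $\Gamma_0(N)$, and let $A/\Q$ be the optimal quotient of $J_0(N)$ attached to $f$. Throughout the paper we assume that $L(A,1)\neq 0$. The groups $A(\Q)$, $A^\vee(\Q)$ and $\Sha(A/\Q)$ are then finite \cite{KL}. Write $c(A)=\prod_\ell c_\ell(A)$ for the product of the Tamagawa numbers, $c_\infty(A)$ for the number of components of $A(\R)$, $\Omega(A)$ for the volume of $A(\R)$, and $m_A$ for the Manin constant. The Birch and Swinnerton-Dyer conjecture predicts that
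\begin{equation}\label{bsd}
\frac{L(A,1)}{\Omega(A)}=\frac{|\Sha(A/\Q)|\cdot c(A)}{|A(\Q)|\cdot|A^\vee(\Q)|}.
\end{equation}
Agashe and Stein \cite[Page 468]{AS} showed that the denominator of the left side divides $c_\infty(A)\, m_A\,|A(\Q)|$. This led them to the following consequence of \eqref{bsd}, which is Conjecture 1.2 of \cite{Mel}.

\begin{conjecture}\label{conj}
The order of $A^\vee(\Q)$ divides $c_\infty(A)\cdot m_A\cdot|\Sha(A/\Q)|\cdot c(A)$.
\end{conjecture}

For prime $N$ the conjecture follows from work of Emerton \cite{Em}. Melistas \cite[Theorem 1.3]{Mel} proved it for semi-stable elliptic curves, using Mazur's list of torsion groups and results of Lorenzini \cite{Lor}, among others. A recent preprint of OpenAI \cite{OAI} announces \eqref{bsd} for all elliptic curves of analytic rank zero, which gives the conjecture in dimension one. In that case $m_A=1$ by Chi, Liu, and Nie \cite{CLN}. Our main result, which uses neither of these two preprints, has no restriction on the dimension or on the reduction of $A$.

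\begin{theorem}\label{main}
Conjecture \ref{conj} holds for every optimal quotient $A/\Q$ of $J_0(N)$ attached to a newform with $L(A,1)\neq0$.
\end{theorem}

In higher dimension there is no list of torsion groups, and the ring $R=\Z[a_1,a_2,\dots]$ need not be the ring of integers $\OO_F$ of its fraction field $F$. Our strategy is to move the problem to an auxiliary variety. Let $B/\Q$ be the abelian variety isogenous to $A$ whose homology is the $\OO_F$-span of the image of $H_1(X_1(N),\Z)$ in $H_1(A,\Q)$. We show that only the primes $\lambda$ of $\OO_F$ with $B(\Q)[\lambda]\neq0$ can cause trouble. At a given prime $p$, the reduction of $A$ is either potentially toric or potentially good, and the next theorem treats the two cases.

\begin{theorem}\label{cases}
Let $p$ be any prime.
\begin{enumerate}
\item If $A$ has potentially toric reduction at $p$, then the $p$-part of $|A^\vee(\Q)|$ divides $c(A)$.
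\item If $A$ has potentially good reduction at $p$, and $\lambda\mid p$ satisfies $B(\Q)[\lambda]\neq0$, then the $\lambda$-part of the Birch and Swinnerton-Dyer formula holds for $B$.
\end{enumerate}
\end{theorem}

When there are enough primes of multiplicative reduction, we prove more than Conjecture \ref{conj} asks for.

\begin{theorem}\label{strong}
Assume that at least three primes $\ell\,\|\,N$ have $a_\ell=1$. Then the odd part of $|A(\Q)|\cdot|A^\vee(\Q)|$ divides $m_A\cdot|\Sha(A/\Q)|\cdot c(A)$. If in addition at least five primes divide $N$ exactly once, then the same is true of the $2$-part.
\end{theorem}

For Part (ii) of Theorem \ref{cases} we prove the required case of Kato's main conjecture \cite{Kato} by transporting it from one auxiliary newform along a congruence. This method goes back to Greenberg and Vatsal \cite{GV}. For Kato's zeta elements and irreducible residual representations it appears in \cite{KLP} and \cite{Nak}, and the use of an integral zeta map on the homology of a modular curve is due to Fukaya and Kato \cite{FK}. Keller and Yin \cite{KY} treat elliptic curves at odd Eisenstein primes of good reduction by anticyclotomic methods. The congruence that we need comes from the unbounded denominators theorem \cite{CDT}. The idea of applying that theorem to roots of modular functions is due to H.~Yin (see \cite{CLN}), and it is applied to rational torsion points in \cite{NNWZZ}. Part (i) of Lemma \ref{expansion} below is a variant of their arguments.

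In Section \ref{toric} we attach $q$-expansions to torsion points and prove Part (i) of Theorem \ref{cases}. Part (ii) occupies Section \ref{good}. In Section \ref{optimal} we return to $A$ and prove Theorems \ref{main} and \ref{strong}.

\section{Case of potentially toric reduction}\label{toric}

For $M\geq5$, let $X_\mu(M)/\Q$ be the model of $X_1(M)$ whose functions are those with rational $q$-expansion, and let $J_\mu(M)$ be its Jacobian. A point $P\in J_\mu(M)(\Q)[p]$ is the class of a rational divisor $D$ whose support avoids $\infty$. Let $u$ be the function with divisor $pD$ and $u(\infty)=1$. For each prime $\ell$, the zeros and poles of $u(q)$ in the open $\ell$-adic unit disc have multiplicities divisible by $p$. The Weierstrass preparation theorem therefore gives
\begin{equation}\label{weier}
u=u_\ell\, w_\ell^{\,p},\qquad u_\ell\in1+q\Z_\ell[[q]],\quad w_\ell\in\Q_\ell(q),\quad w_\ell(0)=1.
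\end{equation}
By the Dieudonn\'e--Dwork lemma, $y\mapsto\frac1p\log\bigl(y(q)^p/y(q^p)\bigr)$ is an isomorphism from $1+q\Z_p[[q]]$ onto $q\Z_p[[q]]$. Applying it to $u_p$ and reducing modulo $p$, we obtain a homomorphism
\[
\LL:J_\mu(M)(\Q)[p]\longrightarrow q\F_p[[q]].
\]

\begin{lemma}\label{expansion}\leavevmode
\begin{enumerate}
\item The map $\LL$ is injective.
\item If $\LL(P)=\sum b_nq^n$, then the sequence $(b_{p^i})_{i\geq0}$ is eventually periodic.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\LL(P)=0$, then $u_\ell$ is a $p$-th power in $1+q\Z_\ell[[q]]$ for $\ell=p$. For $\ell\neq p$ this is automatic. So $u^{1/p}\in1+q\Q[[q]]$ lies in the fraction field of $\Z_\ell[[q]]$ for every $\ell$. Choose a modular form $G\neq0$ of level one with integer coefficients such that $G^pu$ is a holomorphic modular form with integer coefficients. Since each $\Z_\ell[[q]]$ is integrally closed, we have $Gu^{1/p}\in\Z[[q]]$.

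By \cite[Theorem 1.0.1]{CDT}, a modular form with integer coefficients on a subgroup of finite index in $\mathrm{SL}_2(\Z)$ is modular for a congruence subgroup. Hence the stabilizer of $u^{1/p}$ in $\pm\Gamma_1(M)$ is a congruence subgroup. It contains all the unipotent elements of $\Gamma_1(M)$, because the cover defined by $u^{1/p}$ is unramified. By Wohlfahrt's theorem \cite{Woh} it contains $\Gamma(M)$, and so it contains $\Gamma_1(M)$. Thus $D$ is principal.

(ii) Let $u'$ be the multiple of $u$ by a power of $p$ which is a unit in the local ring $\Z_p[[q]]_{(p)}$, and write $u'(q)^p/u'(q^p)=1+px$. Then $x$ is a modular function with $p$-integral expansion, so its reduction $\bar x$ is algebraic over $\F_p(j)$. By \eqref{weier}, $\LL(P)$ is the reduction of $\frac1p\log(1+px)$. This is $\bar x$ for odd $p$ and $\bar x-\bar x^2$ for $p=2$.

The reduction of $j'=q\,dj/dq$ is also algebraic over $\F_p(j)$, because $(j')^{2(p-1)}/E_{4(p-1)}$ is a modular function and $E_{4(p-1)}\equiv1\pmod p$. Hence $\LL(P)\,dq/q$ is a differential of the function field $\F_p(j,j',\bar x)\subset\F_p((q))$. The Cartier operator does not increase the orders of poles, so the orbit of this differential is finite. As the operator sends $\sum b_nq^n\,dq/q$ to $\sum b_{pn}q^n\,dq/q$, the result follows.
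\end{proof}

From now on $\varphi:X_0(N)\to A$ is the natural map with $\varphi(\infty)=0$.

\begin{proof}[Proof of Part (i) of Theorem \ref{cases}]
We have $c(A)=c(A^\vee)$ by the duality of component groups \cite{McC}. It is therefore enough to show that no point $P\in A^\vee(\Q)$ of order $p$ reduces into the identity component of the N\'eron model at every prime. Suppose that $P$ does. Let $\psi:A'\to A$ be the isogeny dual to $A^\vee\to A^\vee/\langle P\rangle$. By optimality, $A^\vee$ is a subvariety of $J_0(N)$. The pullback $\varphi^*\psi$ is the $\mu_p$-torsor over $X_0(N)$ which corresponds to $P$ and is trivial at $\infty$.

Over $\Q_p$, each variety isogenous to $A$ is the rigid analytic quotient of a torus by a lattice. The quotient map identifies the identity components of the formal N\'eron models \cite[Theorem 2.3]{BX}. So $P$ lifts to a point of order $p$ on the torus of $A^\vee$, and $A^\vee\to A^\vee/\langle P\rangle$ is an isomorphism on lattices. Dually, $\psi$ is an isomorphism on tori, and hence on the formal groups of the N\'eron models. The expansion of $\varphi$ at $\infty$ is a point of the formal group of $A$ over $\Z_p[[q]]$, so it lifts through $\psi$. Thus $\LL$ kills the pullback of $P$ to $J_\mu(N)$. By Lemma \ref{expansion} this pullback is zero, that is, $P$ lies in the Shimura subgroup.

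The Shimura subgroup is Cartier dual to a constant group \cite{LO}, so $p=2$. Moreover, $\varphi^*\psi$ is a double cover lying between $X_\mu(N)$ and $X_0(N)$. The cusps of $X_\mu(N)$ above $0$ form one Galois orbit, with field of definition $\Q(\mu_N)^+$. Hence the fibre $\psi^{-1}(\varphi(0))$ is given by a real quadratic field $\Q(\sqrt d)$.

On the other hand, let $\ell$ be any prime. By Lang's theorem and our assumption on $P$, the unramified classes in $H^1(\Q_\ell,\langle P\rangle)$ vanish in $H^1(\Q_\ell,A^\vee)$. By Tate local duality they are orthogonal to $d\in H^1(\Q_\ell,\mu_2)$, which means that $\ord_\ell(d)$ is even. So the positive number $d$ is a square, a contradiction.
\end{proof}

\section{Case of potentially good reduction}\label{good}

We begin with notation. Put $H_A=H_1(A,\Z)$ and $V=H_A\otimes\Q$. Complex conjugation is denoted by $\iota$, and its eigenspaces by the superscripts $\pm$. For a variety $C$ isogenous to $A$, we regard its homology $H_C$ as a lattice in $V$, and the Lie algebra $\Lie\mathcal C$ of its N\'eron model as a lattice in $\Lie A$. For two lattices $X$, $X'$ in the same space, $[X:X']\in\Q_{>0}$ is their generalized index. If they are $\OO_F$-modules, then $[X:X']_\lambda\in\Z$ is the generalized length of $X/X'$ at $\lambda$.

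Let $\partial\in\Lie A$ be the image under $\varphi$ of the tangent vector $\partial/\partial q$ at $\infty$. The Hecke algebra is dual to $S_2(\Gamma_0(N),\Z)$, so the definition of the Manin constant \cite{ARS} reads
\[
m_A=[\Lie\mathcal A:R\partial].
\]
More generally, $\partial\in\Lie\mathcal C$ whenever $H_C$ contains the image of $H_1(X_1(N),\Z)$. Indeed, $X_\mu(N)$ then maps to $C$, and it has a smooth model over $\Z$ with parameter $q$ along $\infty$ \cite[proof of Lemma 6.1.6]{CES}.

Let $e\in V^+$ be the class of the path from $0$ to $\infty$. Under the identification $V^+\otimes\R=\Lie A\otimes\R$ we have $e=\pm\bL\partial$, where $\bL=(L(f^\sigma,1))_\sigma\in F\otimes\R$.

Assume now that $H_C$ is an $\OO_F$-module, and let $\lambda$ be a prime of $\OO_F$. The Tate module $T_\lambda C$ is free of rank two with cyclotomic determinant, so it is isomorphic to $T_\lambda C^\vee$. Choose $\gamma_+\in H_C^+$ and $\partial_C\in\Lie\mathcal C$ which generate these modules at $\lambda$, and write $\gamma_+=\Omega\,\partial_C$ with $\Omega\in F\otimes\R$. Then $\bL/\Omega\in F^\times$. With $\len$ denoting the length at $\lambda$ and $\Phi_\ell$ the component group of $C$ at $\ell$, put
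\begin{align*}
b_\lambda(C)&=\len\Sha(C/\Q)+\len\pi_0(C(\R))+\sum_\ell\len\Phi_\ell(\F_\ell)-2\len C(\Q),\\
h_\lambda(C)&=b_\lambda(C)+[\Lie\mathcal C:\OO_F\partial]_\lambda,
\end{align*}
and
\begin{equation}\label{defect}
\delta_\lambda(C)=\ord_\lambda(\bL/\Omega)-b_\lambda(C)=[H_C^+:\OO_Fe]_\lambda-h_\lambda(C).
\end{equation}
The $\lambda$-part of the Birch and Swinnerton-Dyer formula is the statement $\delta_\lambda(C)=0$. The number $\delta_\lambda(C)$ does not depend on $C$. To see this, note that an $\OO_F$-linear isogeny with $\lambda$-primary kernel does not change $\delta_{\lambda'}$ for $\lambda'\neq\lambda$. By the isogeny invariance of \eqref{bsd} \cite[Section I.7]{Mil}, it does not change $\delta_\lambda$ either.

We can now restate Part (ii) of Theorem \ref{cases}.

\begin{theorem}\label{goodthm}
If $A$ has potentially good reduction at $p$, $\lambda\mid p$, and $B(\Q)[\lambda]\neq0$, then $\delta_\lambda(B)=0$.
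\end{theorem}

Here is an outline of the proof. Kato's zeta elements give a power series $\epsilon$ with integral coefficients, and $\delta_\lambda(B)=0$ if $\epsilon$ is a unit (Lemmas \ref{integral}--\ref{descent}). For each $p$ we find one newform $f'$ for which this series is a unit (Lemma \ref{base}). We then show that $f$ and $f'$ give rise to the same homomorphism modulo $\lambda$ on the homology of some $X_1(M)$ (Proposition \ref{congruence}). This forces the two series to have the same reduction, up to a unit.

\begin{emptyremark}
Let $\OO$ be the ring of integers of a finite extension $K$ of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. A bar denotes reduction modulo $\varpi$. We enlarge $\OO$ when convenient, since this does not affect whether an element is integral or a unit. For a Galois module $X$ put
\[
k=\Q,\quad Y(X)=X^-\quad\text{if $p$ is odd};\qquad k=\Q(i),\quad Y(X)=X\quad\text{if $p=2$}.
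\]
Let $k_\infty=\bigcup k_n$ be the cyclotomic $\Z_p$-extension of $k$. Put $\Gamma=\Gal(k_\infty/k)$, $\Delta=\Gal(k/\Q)$ and $\Lambda=\OO[[\Gamma]]$. Fix a finite set $S$ of primes which contains $p$ and the prime divisors of all the levels that occur, and put
\[
\bH^i(X)=\varprojlim_nH^i(\OO_{k_n}[1/S],X),\qquad \bH(X)=\bH^1(X)\otimes_\Lambda\Lambda_{(\varpi)}.
\]
Since $\bH^0=0$, the functor $\bH$ is left exact, and it takes lattices to free modules over the discrete valuation ring $\Lambda_{(\varpi)}$.

For a character $\chi$ of $\Gal(k_n/\Q)$ and a class $z=(z_n)$, write $\exp^*_\chi z=\sum_\sigma\chi(\sigma)\,\sigma(\exp^*z_n)$. For a homology class $x$, write $x^\chi$ for its projection to the eigenspace $\iota=-\chi(-1)$. We denote by $\per$ the period map on differentials, composed with Poincar\'e duality.
\end{emptyremark}

\begin{theorem}[Kato]\label{kato}
Let $f_1$ be a newform of weight $2$, level $N_1$, and any character. Let $W$ be the corresponding two-dimensional quotient of $H_1(X_1(N_1),K)$.
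\begin{enumerate}
\item There is a linear map $\bz:W\to\bH^1(W)$ such that, for every rational class $\gamma$ and every $\chi$, the differential $\exp_\chi^*\bz(\gamma)$ is algebraic and
\[
\per(\exp^*_\chi\bz(\gamma))^\chi=L_S(\bar f_1,\chi,1)\,\gamma^\chi,
\]
where $\bar f_1$ is the complex conjugate form. It induces an injection $Y(W)\otimes\Lambda\to\bH^1(W)$ with torsion cokernel. The module $\bH^2(W)$ is torsion. For lattices in $W$ the module $\bH^1$ is torsion-free, and its elements are determined by the maps $\exp^*_\chi$. If $p=2$ and $\Delta=\{1,\tau\}$, then $\bz\iota=-\tau\bz$.
\item If $f_1$ has potentially good reduction at $p$, then on each eigenspace of $\Delta$ the characteristic ideal of $\bH^2(W)$ divides that of the cokernel in \textup{(i)}, in the ring $\Lambda[1/p]$.
\item Let $M\geq5$ and $\widetilde H=H_1(X_1(M),\mathrm{cusps};\OO)$. There are an element $\nu\in\Lambda\smallsetminus\varpi\Lambda$ and, for each Manin symbol $\gamma\in\widetilde H$, a class $z_\gamma\in\bH^1(\widetilde H)$, such that $\exp^*_\chi z_\gamma$ is algebraic and
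\[
\per(\exp^*_\chi z_\gamma)^\chi=\chi^{-1}(\nu)\,Z_S(\chi,1)\,\gamma^\chi.
\]
Here $Z_S(\chi,s)$ is the twisted Dirichlet series of the Hecke operators prime to $S$. It acts on each copy of $W$ by $L_S(\bar f_1,\chi,s)$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) are \cite[Theorems 12.4 and 12.5]{Kato}, together with the nonvanishing result \cite[Theorem 13.5]{Kato}, after a Tate twist. They hold for all $p$ and with no hypothesis on the residual representation. Kato states them for $S=\{p\}$. Adding a prime to $S$ multiplies both $\bz$ and the characteristic ideal of $\bH^2$ by the Euler factor at that prime. Part (iii) is \cite[Theorems 5.6 and 9.6]{Kato} for the classes ${}_{c,d}z^{(p)}_{1,M,p^n}(2,1,1,\xi,S)$ with $\xi\in\mathrm{SL}_2(\Z)$. We take $c=d=1+12pM$, so that $\nu=(c^2-c\sigma_c)^2$.

The representations $W$ are absolutely irreducible \cite{Rib} and pairwise non-isomorphic. Hence $\bz$ extends to all their finite direct sums, and it \emph{commutes with every Galois equivariant linear map} between such sums. In particular it is defined on $H_1(X_1(M),K)$.

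\begin{lemma}\label{integral}
If $H=H_1(X_1(M),\OO)$, then $\bz(H)\subset\bH(H)$.
\end{lemma}

\begin{proof}
Write a class $\gamma\in H_1(X_1(M),\Z)$ as an integral combination $\sum n_j\gamma_j$ of Manin symbols, and put $z=\sum n_jz_{\gamma_j}\in\bH^1(\widetilde H)$. Let $D=\widetilde H/H$ be the module of cuspidal divisors of degree zero. Then $D\otimes K$ is a sum of Dirichlet characters $\psi$.

Consider the specialization of $z$ in $H^1(\Z[1/S],K(\psi\chi))$. If $\psi\chi$ is even and nontrivial, then this group is zero, by Leopoldt's conjecture for abelian fields \cite{Bru}. If $\psi\chi$ is odd, then $\exp^*$ is injective on it, since a class in the kernel is unramified everywhere. In that case Part (iii) of Theorem \ref{kato} computes the dual exponential, and it is zero because $\gamma$ has trivial boundary. So the image of $z$ in $\bH^1(D)$ vanishes at all but finitely many $\chi$. It is therefore torsion, and it is zero in the free module $\bH(D)$. Hence $z\in\bH(H)$.

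The degeneracy maps give a family of projections from $H\otimes K$ to the various $W$, whose kernels intersect trivially. They commute with $\exp^*$, with $\per$, and with the Hecke operators prime to $S$. Comparing Parts (i) and (iii) of Theorem \ref{kato} under each projection gives $z=\nu\,\bz(\gamma)$. Finally, $\nu$ is a unit in $\Lambda_{(\varpi)}$.
\end{proof}

\begin{emptyremark}\label{epsilon}
Assume the hypotheses of Theorem \ref{goodthm}, and let $T=T_\lambda B\otimes\OO$. Since $T$ is a quotient of $H_1(X_1(N),\OO)$, Lemma \ref{integral} gives $\bz(T)\subset\bH(T)$. The rational torsion point gives an exact sequence
\begin{equation}\label{ext}
0\longrightarrow\F\xrightarrow{\ i\ }\bar T\xrightarrow{\ g\ }\F(1)\longrightarrow0.
\end{equation}
The groups $\bH^2(\F)$ and $\bH^2(\F(1))$ are finite, by the theorem of Ferrero and Washington \cite{FW} for $\Q(\mu_{2p})$; compare \cite{CS}. So $\bH^2(T)\otimes\Lambda_{(\varpi)}=0$, and $\bH$ is exact on \eqref{ext}. By the Euler characteristic formula, $\bH(X)$ and $Y(X)$ have the same rank for $X=\F$ and for $X=\F(1)$.

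Let $\mathcal D(T)$ be the inverse determinant over $\Lambda$ of the perfect complex which computes the groups $\bH^i(T)$. It is a free $\Lambda$-module of rank one, and its localization at $(\varpi)$ is $\det\bH(T)$. Define $\epsilon$, up to a unit, by
\[
\Lambda\cdot(\det\bz)(\det Y(T))=\epsilon\,\mathcal D(T).
\]

For a character $\chi$ of $\Delta$, let $B_\chi$ and $T_\chi$ be the twists of $B$ and $T$. Let $\bH^i_\Q$ denote Iwasawa cohomology over the $\Z_p$-extension of $\Q$, with ramification allowed at $S$ and at infinity. Choose a rational class $\gamma$ which generates $T_\chi/T_\chi^+$, and let $z_\chi\in\bH^1_\Q(T_\chi)\otimes K$ be the corestriction of $\bz(\gamma)$. Put
\[
\epsilon_\chi=\ch\bigl(\bH^1_\Q(T_\chi)/\Lambda z_\chi\bigr)\big/\ch\bH^2_\Q(T_\chi).
\]
Here and below, an expression involving a non-integral class is defined by clearing denominators.
\end{emptyremark}

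\begin{lemma}\label{product}
Each $\epsilon_\chi$ lies in $\Lambda$, and $\epsilon=\prod_\chi\epsilon_\chi$ up to a unit.
\end{lemma}

\begin{proof}
At the height one primes other than $(\varpi)$, this follows from Part (ii) of Theorem \ref{kato}. Let $\bM=\bH(T)$, and let $\bN\subset\bM$ be the submodule generated by $\bz(Y(T))$. The valuation of $\epsilon$ at $(\varpi)$ is $\len(\bM/\bN)\geq0$. This settles the case of odd $p$, where $\epsilon=\epsilon_1$.

Let $p=2$. The Hochschild--Serre spectral sequence gives
\[
\bH^{j+1}_\Q(T_\chi)\otimes\Lambda_{(\varpi)}=H^j(\Delta,\bM\otimes\chi).
\]
For $j=2$ the left side is $H^3(\R,T_\chi)\otimes\Lambda_{(\varpi)}$. Also $\bN\cong T\otimes\Lambda_{(\varpi)}$, with $\tau$ acting as $-\iota$. As $\tau$ has eigenvalues $1$ and $-1$, it follows that all the Tate cohomology groups of $\Delta$ in $\bM$ and in $\bN$ have the same length. Therefore, with $\pm=\chi(\tau)$, the valuation of $\epsilon_\chi$ is
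\[
\len\bigl((1\pm\tau)\bM/(1\pm\tau)\bN\bigr)=\len\bigl(\bM^{\tau=\pm1}/\bN^{\tau=\pm1}\bigr)\geq0.
\]
The exact sequence $0\to\bM^{\tau=-1}\to\bM\to(1+\tau)\bM\to0$, and its analogue for $\bN$, show that the two valuations add up to $\len(\bM/\bN)$.
\end{proof}

The next lemma is the usual descent computation (compare \cite[Section 14]{Kato}). We include it because we need the prime $2$.

\begin{lemma}\label{descent}
Take $\OO=\OO_{F,\lambda}$. If $L(f,\chi,1)\neq0$, then the constant term of $\epsilon_\chi$ has valuation $\delta_\lambda(B_\chi)$.
\end{lemma}

\begin{proof}
Write $C=B_\chi$, and let $H^j$ be the cohomology of $T_\chi$ over $\Q$ with ramification allowed at $S$ and at infinity. Let $z\in H^1\otimes K$ be the image of $z_\chi$. For $\ell\in S$, let $P_\ell\in F$ be the inverse of the Euler factor of $C$ at $s=1$.

Scale the $F$-bilinear Weil pairing so that it is perfect on $T_\chi$. Then $\langle\gamma,\gamma_+\rangle$ is a unit. Pairing the formula in Part (i) of Theorem \ref{kato} with $\gamma_+=\Omega\,\partial_C$, we find that
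\begin{equation}\label{value}
\ord_\lambda\langle\exp^*z,\partial_C\rangle=\ord_\lambda(\bL/\Omega)+\sum_{\ell\in S}\ord_\lambda P_\ell.
\end{equation}
Let $C_p$ be the $\lambda$-adic completion of $C(\Q_p)$ and put $H^1_s=H^1(\Q_p,T_\chi)/C_p$. Since $C(\Q)$ and $\Sha(C/\Q)$ are finite, Poitou--Tate duality gives an exact sequence
\[
0\to C(\Q)_\lambda\to H^1/z\to H^1_s/z\to\Sha(C/\Q)_\lambda\to H^2\to\!\bigoplus_{v\in S\cup\{\infty\}}\!\!H^2(\Q_v,T_\chi)\to C(\Q)_\lambda^*\to0,
\]
where $*$ is the Pontryagin dual. By local duality, $H^2(\Q_v,T_\chi)$ has the length of $\pi_0(C(\R))$ for $v=\infty$, and that of $C(\Q_v)[\lambda^\infty]$ otherwise. Also $H^1_s=\mathrm{Hom}(C_p,\OO)$, so
\[
\len(H^1_s/z)=\ord_\lambda\langle\exp^*z,\partial_C\rangle-[\log C_p:\OO\partial_C]_\lambda.
\]
The $\F_\ell$-points of the identity component of $\mathcal C$ have length $\ord_\lambda(\ell P_\ell)$. The reduction filtration therefore gives
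\begin{align*}
\len C(\Q_\ell)[\lambda^\infty]&=\len\Phi_\ell(\F_\ell)+\ord_\lambda P_\ell\qquad(\ell\neq p),\\
\len C(\Q_p)[\lambda^\infty]+[\log C_p:\OO\partial_C]_\lambda&=\len\Phi_p(\F_p)+\ord_\lambda P_p.
\end{align*}
Combining these equalities with \eqref{value}, we obtain $\len(H^1/z)-\len H^2=\delta_\lambda(C)$.

On the other hand, there is an exact sequence
\[
0\to\bH^1_\Q(T_\chi)_\Gamma\to H^1\to\bH^2_\Q(T_\chi)^\Gamma\to0.
\]
Moreover $H^2=\bH^2_\Q(T_\chi)_\Gamma$, because $\bH^3_\Q(T_\chi)=H^3(\R,T_\chi)\otimes\Lambda$ has no $\Gamma$-invariants. As $\bH^1_\Q(T_\chi)$ is torsion-free, the constant term of $\epsilon_\chi$ also has valuation $\len(H^1/z)-\len H^2$.
\end{proof}

We use primes to denote the objects attached to a second newform $f'$.

\begin{lemma}\label{base}
For each $p$ there is a pair $(f',\lambda')$ which satisfies the hypotheses of Theorem \ref{goodthm} and has $L(f',1)\neq0$, such that the following hold for every admissible set $S$.
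\begin{enumerate}
\item The series $\epsilon'$ is a unit.
\item The map $\bar\bz:Y(\bar T')\to\bH(\bar T')$ sends $Y(\ker g')$ into $\bH(\ker g')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $p=2$. Let $f'$ have level $15$, so that $B'=X_1(15)$. This elliptic curve has discriminant $-15$ and a rational point of order $2$. Both $B'$ and its twist by $-1$, of conductor $240$, have analytic rank zero. They satisfy \eqref{bsd}, as do all elliptic curves of analytic rank zero and conductor less than $5000$ \cite{CM}. So (i) follows from Lemmas \ref{product} and \ref{descent}. Since the discriminant is negative, $\ker g'=(1+\iota)\bar T'$. The involution $\tau$ acts trivially on $\bH(\F(1))$, which is a line in characteristic $2$. Hence $g'\bar\bz(1+\iota)=(1+\tau)g'\bar\bz=0$, and this is (ii).

Now let $p$ be odd, so that (ii) is vacuous. Choose a prime $N'\equiv1\pmod{12p}$. The function $u=\eta(z)^2/\eta(N'z)^2$ on $X_0(N')$ has divisor $\frac{N'-1}{12}((0)-(\infty))$. Its leading coefficients at $\infty$ and $0$ are $1$ and $N'$. By Mazur \cite[II.16 and III.1]{Maz}, the group $J_0(N')(\Q)[p]$ is generated by the class of the torsor $u^{1/p}$, and the kernel of the Eisenstein maximal ideal above $p$ is $\Z/p\Z\oplus\mu_p$. Let $(f',\lambda')$ lie over this ideal, and let $T_0$ be the $\OO$-span of the image of $H_1(X_0(N'),\Z)$. Then $\bar T_0\cong\F\oplus\F(1)$. The quotient $T_0/T'$ comes from the Shimura covering and has trivial Galois action. So $T'$ also maps onto $\F(1)$, and $B'(\Q)[\lambda']\neq0$.

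Let $C$ be the variety with $H_C=\OO_{F'}H_{A'}+\OO_{F'}e'$. Its Tate module is $T_1=T_0+\OO e'$. Suppose that $T_1$ maps onto $\F(1)$. Since $T_1^-=T_0^-$, the corresponding torsor over $C$ pulls back to a nonzero $\F$-multiple of the torsor $u^{1/p}$. The two cusps have the same image in $C$, so this pullback has isomorphic fibres over them. This is impossible, as $N'$ is not a $p$-th power. Hence $C(\Q)[\lambda']=0$ and $T_1\neq T_0$.

It follows that $L(f',1)\neq0$, that $T_1^+=\OO e'$, and that $h_{\lambda'}(C)\geq0$. By \eqref{defect} we have $\delta_{\lambda'}(B')=\delta_{\lambda'}(C)\leq0$. Since $\epsilon'\in\Lambda$, Lemma \ref{descent} shows that it is a unit.
\end{proof}

Fix $f'$ as in Lemma \ref{base}, and let $S$ be the set of primes dividing $pNN'$.

\begin{proposition}\label{congruence}
There are a level $M$ with prime divisors in $S$ and Galois equivariant maps
\[
\pi:H_1(X_1(M),\OO)\to T,\qquad\pi':H_1(X_1(M),\OO)\to T'
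\]
such that $g\bar\pi=g'\bar\pi'\neq0$. If $p=2$, then $\pi$ is surjective.
\end{proposition}

\begin{proof}
Compose $g$ with the surjection $H_1(X_1(N),\OO)\to T$. By the Weil pairing, the result is a nonzero element of $J_\mu(N)(\Q)[p]\otimes\F$. Let $\sum b_nq^n$ be its image under $\LL$, and let $D_g=\sum b_nn^{-s}$, a formal Dirichlet series over $\F$. By Part (i) of Lemma \ref{expansion} we have $D_g\neq0$.

Our element is fixed by the diamond operators and has Hecke eigenvalues $a_\ell$. On the corresponding functions, modulo constants and $p$-th powers, the $\ell$-th Hecke operator sends $u(z)$ to $u(\ell z)\prod_{b\bmod\ell}u((z+b)/\ell)$. The first factor is omitted if $\ell\mid N$. So for $\ell\neq p$ we have
\[
\ell\, b_{\ell n}+b_{n/\ell}=a_\ell b_n,
\]
where the second term is omitted if $\ell\mid N$ or $\ell\nmid n$. It follows that
\[
D_g=\Bigl(\sum_{j\geq0}b_{p^j}p^{-js}\Bigr)\sum_{p\nmid n}\frac{a_n}{n}\,n^{-s}.
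\]
The first factor is a rational function of $p^{-s}$, by Part (ii) of Lemma \ref{expansion}. The second is an Euler product. The same holds for $g'$, and $a_\ell=\ell+1=a'_\ell$ in $\F$ for $\ell\notin S$. Since formal Dirichlet series over $\F$ form an integral domain, there are nonzero finite sums $Q=\sum r_dd^{-s}$ and $Q'=\sum r'_dd^{-s}$, involving only primes in $S$, such that
\[
QD_g=Q'D_{g'}\neq0.
\]

Let $M$ be the least common multiple of all the numbers $dN$ and $dN'$ that occur. Let $\pi_d:H_1(X_1(M),\OO)\to T$ be induced by $z\mapsto dz$. After tensoring with $K$ it factors through the homology of $X_0(M)$. So it is Galois equivariant, both for $X_\mu(M)$ and for Kato's model of $X_1(M)$. Lift the $r_d$ to $\OO$, put $\pi=\sum r_d\pi_d$, and define $\pi'$ in the same way. Pulling back by $z\mapsto dz$ replaces $q$ by $q^d$, so the Dirichlet series of $g\bar\pi$ and $g'\bar\pi'$ are $QD_g$ and $Q'D_{g'}$. Lemma \ref{expansion} at level $M$ now gives $g\bar\pi=g'\bar\pi'\neq0$.

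If $p=2$ and $\pi$ is not surjective, then there is an equivariant surjection $g_1:\bar T\to\F=\F(1)$ with $g_1\bar\pi=0$. This gives $QD_{g_1}=0$, although both factors are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{goodthm}]
Let $H=H_1(X_1(M),\OO)$ and $\xi=g\bar\pi=g'\bar\pi'$. By Lemma \ref{integral}, the map $\bz$ has reductions $\bar\bz$ on $\bar H$, $\bar T$ and $\bar T'$. They commute with the reductions of all equivariant maps between $H$, $T$ and $T'$. By Part (ii) of Lemma \ref{base}, the map $\bar\bz$ on $\bar T'$ induces maps
\[
\zeta_0:Y(\F)\to\bH(\F),\qquad\zeta_1:Y(\F(1))\to\bH(\F(1))
\]
on the submodule and the quotient in \eqref{ext}. We claim that $\bar\bz$ on $\bar T$ also respects \eqref{ext}, and that it induces the same two maps.

For the submodule there is nothing to prove unless $p=2$. In that case, identify $H$, $T$ and $T'$ with their duals twisted by $(1)$, using Poincar\'e duality and the determinants. We can normalize these identifications so that $i$ and $i'$ are the adjoints of $g$ and $g'$. The adjoints $\pi^*:T\to H$ and $\pi'^*:T'\to H$ then satisfy $\bar\pi^*i=\bar\pi'^*i'$. Therefore
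\[
\bar\pi^*\,\bar\bz\, i=\bar\bz\,\bar\pi^*i=\bar\bz\,\bar\pi'^*i'=\bar\pi'^*i'\zeta_0=\bar\pi^*i\,\zeta_0.
\]
Since $\pi$ is surjective and $\bH$ is left exact, $\bar\pi^*$ is injective on $\bH(\bar T)$. So $\bar\bz\,i=i\,\zeta_0$.

For the quotient, and for any $p$, we have on $Y(\bar H)$
\[
g\,\bar\bz\,\bar\pi=\xi\,\bar\bz=g'\,\bar\bz\,\bar\pi'=\zeta_1\,\xi.
\]
As $\xi$ is surjective, the claim follows.

Determinants commute with base change and are multiplicative in exact sequences. So $\mathcal D(T)/\varpi$ and $\mathcal D(T')/\varpi$ are both identified with $\mathcal D(\F)\otimes\mathcal D(\F(1))$, formed over $\Lambda/\varpi$. In both cases $\det\bar\bz$ corresponds to $\det\zeta_0\otimes\det\zeta_1$, up to a unit. Hence $\epsilon$ and $\epsilon'$ generate the same ideal of $\Lambda/\varpi$, and $\epsilon$ is a unit. By Lemma \ref{product} so is $\epsilon_1$, and Lemma \ref{descent} gives $\delta_\lambda(B)=0$.
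\end{proof}

\section{Optimal quotients}\label{optimal}

It remains to pass from $B$ to $A$. For $C$ isogenous to $A$, put
\[
\Theta(C)=\frac{c_\infty(C)\cdot[\Lie\mathcal C:R\partial]\cdot|\Sha(C/\Q)|\cdot c(C)}{|C(\Q)|\cdot|C^\vee(\Q)|}.
\]
Conjecture \ref{conj} says that $\Theta(A)\cdot|A(\Q)|$ is an integer. The group $\pi_0(C(\R))=H^1(\R,H_C)$ has the same order as $H_C^+/(1+\iota)H_C$, because $V^+$ and $V^-$ have the same dimension. If $H_C$ is an $\OO_F$-module, then the two groups have the same length at each $\lambda$. In that case we put
\[
h^0_\lambda(C)=h_\lambda(C)-\len\pi_0(C(\R)).
\]

\begin{lemma}\label{order}
Let $Z\subset V^+$ be an $R$-lattice which contains $(1+\iota)H_A$. Put $n_\lambda=h_\lambda(B)+[\OO_FZ:H_B^+]_\lambda$. Then $n_\lambda\geq h^0_\lambda(B)$, and for every prime $p$
\[
\ord_p\bigl(\Theta(A)\,[Z:H_A^+]\bigr)\geq\sum_{\lambda\mid p}[\OO_F/\lambda:\F_p]\cdot n_\lambda.
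\]
\end{lemma}

\begin{proof}
The first inequality holds because $\OO_FZ$ contains $(1+\iota)H_B$.

The volume of $C(\R)$ is $c_\infty(C)$ times the covolume of $H_C^+$ with respect to $\Lie\mathcal C$. So the isogeny invariance of \eqref{bsd} says that $\Theta(B)=\Theta(A)[H_B^+:H_A^+]$. Hence
\[
\Theta(A)\,[Z:H_A^+]=\Bigl(\frac{\Theta(B)}{[\OO_F:R]}\,[\OO_FZ:H_B^+]\Bigr)\cdot\frac{[\OO_F:R]}{[\OO_FZ:Z]}.
\]
The valuation of the first factor is the sum in the statement. To see that the second factor is $p$-integral, tensor with an unramified extension of $\Z_p$ whose residue field has more than $[F:\Q]$ elements. A vector space over that field is not a union of $[F:\Q]$ proper subspaces. So $Z$ now contains a generator $x$ of $\OO_FZ$, and $Rx\subset Z\subset\OO_Fx$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a prime $p$. By Part (i) of Theorem \ref{cases} we may assume that $A$ has potentially good reduction at $p$. Take $Z=H_A^++Re$. The class of $e$ in $V/H_A$ is the rational point $\pm\varphi(0)$, so $Z/H_A^+$ is a subgroup of $A(\Q)$. By Lemma \ref{order} it is enough to show that $n_\lambda\geq0$ for all $\lambda\mid p$.

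If $B(\Q)[\lambda]=0$, then every term of $h^0_\lambda(B)$ is nonnegative, so $n_\lambda\geq0$. If $B(\Q)[\lambda]\neq0$, then Theorem \ref{goodthm} and \eqref{defect} give $h_\lambda(B)=[H_B^+:\OO_Fe]_\lambda$. Hence $n_\lambda=[\OO_FZ:\OO_Fe]_\lambda\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}]
By Lemma \ref{order} with $Z=(1+\iota)H_A$, it is enough to show that $h^0_\lambda(B)\geq0$ for the primes $\lambda$ in question. The Galois stable lattices in $V_\lambda$, up to scaling, form a finite subtree of the Bruhat--Tits tree. Let $n$ be its diameter, and put $a=\ord_\lambda(2)$ and $m=\min(n/2,a)$. The tree has one central vertex if $n$ is even and two if $n$ is odd. All averages below are taken over these vertices.

Each vertex is represented by a quotient $C$ of $B$ by a cyclic $\lambda$-primary module, whose length $d$ is the distance from $B$. Since $\delta_\lambda(C)=\delta_\lambda(B)$, we have
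\[
h^0_\lambda(C)-h^0_\lambda(B)=[(1+\iota)H_C:(1+\iota)H_B]_\lambda\leq d.
\]
Consequently
\begin{equation}\label{tree}
h^0_\lambda(B)\geq\sum_{\ell\|N}\len\Phi_\ell(\F_\ell)-2\len C(\Q)-d,
\end{equation}
where $\Phi_\ell$ is the component group of $C$. The average of $d$ is at most $n/2$.

Let $\ell\,\|\,N$. By the $\ell$-adic uniformization of $C$, the $\lambda$-part of $\Phi_\ell(\overline\F_\ell)$ is cyclic, and Frobenius acts on it by $a_\ell$. Its length goes up by one along the edge which points towards the toric line in $V_\lambda$, and down by one along every other edge. So on a path of length $n$ it is a nonnegative concave function with slopes $\pm1$, and its average at the centre is at least $n/2$. Hence the average of $\len\Phi_\ell(\F_\ell)$ is at least $n/2$ if $a_\ell=1$, and at least $m$ if $a_\ell=-1$.

At a central vertex, write $C(\Q)_\lambda\cong\OO_F/\lambda^{t_1}\oplus\OO_F/\lambda^{t_2}$ with $t_1\geq t_2$. All its submodules are Galois stable, so $t_1\leq\lceil n/2\rceil$ and $t_2\leq\lfloor n/2\rfloor$. Also $t_2\leq a$, since $\det\iota=-1$. We claim that the average of $t_1+t_2$ is at most $n/2+m$. This is clear unless $n$ is odd and $n>2a$. In that case, suppose that $t_1=(n+1)/2$. A point $P$ of order $\lambda^{t_1}$ gives a path which must begin with the central edge. Since $2P=(1+\iota)P$ is nonzero, this edge points towards the line $V_\lambda^+$. That can happen at only one of the two central vertices, which proves the claim.

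If $\lambda$ is odd, then $m=0$. If $\lambda\mid2$, then we have two more primes $\ell\,\|\,N$ besides the three split ones. In both cases, averaging \eqref{tree} gives
\[
h^0_\lambda(B)\geq\frac{3n}2+2m-2\Bigl(\frac n2+m\Bigr)-\frac n2=0.\qedhere
\]
\end{proof}

\end{document}
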